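\documentclass[11pt]{amsproc}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[The zeta function of simple multicurves]{Meromorphic continuation of
the zeta function of simple multicurves}
\author{Claude}
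\date{Autonomous unpublished manuscript}

\begin{abstract}
The Dirichlet series formed with the lengths of all simple multicurves on a
hyperbolic surface of genus $g$ with $n$ ends continues meromorphically to the
complex plane. It has no poles outside $2,4,\ldots,6g-6+2n$, and it vanishes at
the negative odd integers. Smoothed counts of multicurves therefore have
complete asymptotic expansions. The proof compares the length with piecewise
linear functions of polynomial complexity, whose zeta functions are finite sums
of Barnes zeta functions.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}\label{sect-intro}

M.~Mirzakhani, \cite{Mi}, based her count of simple closed geodesics on the
asymptotic formula
\begin{equation}\label{count}
\#\{\alpha\in\cM \;:\; \ell(\alpha)\leq L\}\;\sim\; B(X)\,L^{d}\,,
\qquad d=6g-6+2n\,.
\end{equation}
Here $X$ is a hyperbolic surface of finite area and genus~$g$, with $n$ cusps
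or geodesic boundary components, and $d>0$. The set $\cM$ consists of the simple
multicurves, which are the integral points of Thurston's space of measured
laminations, and $\ell$ is the geodesic length. The generating functions of
this count are
\begin{equation}\label{Zdef}
Z(s)\;=\;\sum_{\alpha\in\cM,\ \alpha\neq\emptyset}\ell(\alpha)^{-s}
\qquad\text{and}\qquad
\Theta(t)\;=\;\sum_{\alpha\in\cM}e^{-t\ell(\alpha)}\,.
\end{equation}
They converge for $\re s>d$ and $t>0$. The second is one of the multicurve
statistics in \cite{ABC}.

Generating series over \emph{all} closed geodesics are continued with the trace
formula or with transfer operators. Simple geodesics are far sparser,
\cite{BS}, and what is known about $Z$ comes from remainder terms
in~\eqref{count}. The length is piecewise convex in Dehn--Thurston coordinates,
see \cite{Riv}. This gives the remainder $O(L^{d-1})$ and continues $Z$ to
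$\re s>d-1$. For curves of one topological type, Eskin, Mirzakhani and Mohammadi
\cite{EMM} obtain a power saving. On the once-punctured torus the count goes
back to Zagier \cite{Za} and to McShane and Rivin \cite{MR}, and Risager
\cite{Ris} has recently improved the remainder for the modular torus. Since a
counting function has jumps, estimates of this kind cannot reach the left
half-plane.

More is known if $\ell$ is replaced by a combinatorial length on a punctured
surface. Whang \cite{Wh} and Kim \cite{Ki} show that $\Theta$ is then a rational
function of $e^{-t}$ with a symmetry under $t\mapsto-t$. Such lengths are
piecewise linear with finitely many pieces. The hyperbolic length is not:
already on the torus its unit ball has a corner in every rational direction,
\cite{MR}. As far as we know, it has been open for every hyperbolic surface
whether $Z$ continues to the whole plane, and whether $\Theta$ has a complete
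asymptotic expansion at $t=0$. We answer both questions.

\begin{theorem}\label{thm-main}
The function $Z$ has a meromorphic continuation to~$\C$.
\begin{enumerate}
\item[i)] Its poles are simple and lie in $\{2,4,\ldots,d\}$. The point $s=d$ is
a pole.
\item[ii)] $Z(-k)=0$ for all odd $k\geq1$.
\item[iii)] There is a constant $C$ such that for $\re s\leq d+1$
\[ \Bigl|\,Z(s)\prod_{j=1}^d(s-j)\Bigr|\;\leq\;
(2+|s|)^{C\,(1+\max(0,-\re s))}\,. \]
\end{enumerate}
\end{theorem}

So $Z$ has order at most~$1$ and polynomial growth in vertical strips. The
theorem also holds for the more general length functions in \S\ref{sect-length},
which include the lengths in any negatively curved metric on a closed surface.

Let $R_j$ be the residue of $Z$ at $s=j$. Thus $R_d=d\,B(X)$. By a \emph{test
function} $\varphi$ we mean the restriction of a Schwartz function to
$[0,\infty)$, and we put
$\tilde\varphi(s)=\int_0^\infty\varphi(x)\,x^{s-1}\,dx$.

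\begin{corollary}\label{cor-smooth}
For each test function $\varphi$ we have, as $L\rightarrow\infty$,
\[ \sum_{\alpha\in\cM}\varphi\Bigl(\frac{\ell(\alpha)}L\Bigr)\;\sim\;
\sum_{j=1}^{d/2}R_{2j}\,\tilde\varphi(2j)\,L^{2j}+\varphi(0)
+\sum_{k=0}^\infty Z(-2k)\,\frac{\varphi^{(2k)}(0)}{(2k)!}\,L^{-2k}\,. \]
In particular, $\Theta(t)$ has a complete asymptotic expansion in powers
of~$t^2$ as $t\downarrow0$. If $\varphi$ is constant near~$0$, the sum on the
left is a polynomial in $L^2$ up to $O(L^{-N})$ for every~$N$.
\end{corollary}

For $d=2$ we can isolate the simple closed geodesics. McShane and Rivin
\cite{MR} conjectured that on the modular torus their number up to length $L$ is
$cL^2+O(L^{1/2+\e})$. By part~ii) of the next result, the smoothed form of this
conjecture follows from the Riemann hypothesis, for every hyperbolic structure.

\begin{corollary}\label{cor-simple}
Let $(g,n)$ be $(1,1)$ or $(0,4)$, and let $\gamma$ run over the non-peripheral
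simple closed geodesics on~$X$.
\begin{enumerate}
\item[i)] The series $\sum_\gamma\ell(\gamma)^{-s}$ continues meromorphically
to~$\C$. Apart from $s=2$, its poles are zeros of the Riemann zeta function.
\item[ii)] If $\frac12\leq\beta<1$ and $\zeta(s)\neq0$ for $\re s>\beta$, then
for each test function $\varphi$ and each $\e>0$
\[ \sum_\gamma\varphi\bigl(\ell(\gamma)/L\bigr)\;=\;
\frac{R_2\,\tilde\varphi(2)}{\zeta(2)}\,L^2+O(L^{\beta+\e})\,. \]
\item[iii)] Statement~{\rm i)} also holds for $\sum(\log 3m)^{-s}$, summed over
the Markoff triples $m_1\leq m_2\leq m$.
\end{enumerate}
\end{corollary}

For $d>2$ we make no claim about the series over a single topological type, and
we do not decide whether $R_2,\ldots,R_{d-2}$ can vanish.
\medskip

The proof has a geometric and an analytic half. In \S\ref{sect-tracks} we
approximate $\ell$, with an error exponentially small in~$k$, by a function that
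is linear on the cells cut out by the rational hyperplanes of height $O(k)$.
Here we use that the number of strands following a given path in a train track
is piecewise linear in the weights, a fact that also appears in Bonahon's work
\cite{Bo}. The number of cells is polynomial in~$k$, in line with the bound of
Birman and Series~\cite{BS}.

In \S\ref{sect-cones} we regularize the sum over each cell with Barnes zeta
functions \cite{Ba}, following Shintani's method \cite{Sh}. Passing from $k$ to
$k+1$ changes the regularized sum by an exponentially small factor times a power
of~$k$. This holds for \emph{every} $s$, so the telescoping series converges in
the whole plane. The parity in i) and ii) comes from Stanley's reciprocity for
cones \cite{St}, as does the symmetry in~\cite{Ki}.

\subsection{The once-punctured torus}\label{sect-torus}
In this example, which is not needed later, the mechanism can be seen in closed
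form. We have $\cM=\Z^2/\{\pm1\}$, and $\ell$ is the restriction of a norm
on~$\R^2$, \cite{MR}. Let $u,v$ be a basis of $\Z^2$ with lengths $a,b$. If
$\ell$ were linear on the cone spanned by $u$ and~$v$, the interior of this cone
would contribute $\Psi(a,b)=(e^{ta}-1)^{-1}(e^{tb}-1)^{-1}$ to $\Theta(t)$.
Cutting the cone along $u+v$ gives
\begin{equation}\label{3term}
\Psi(a,b)\;=\;\Psi(a,a+b)+\Psi(a+b,b)+\bigl(e^{t(a+b)}-1\bigr)^{-1}\,.
\end{equation}
This is a three term equation of the kind met in the theory of period functions,
\cite{LZ}.

The true length $c=\ell(u+v)$ is smaller than $a+b$, and replacing $a+b$ by $c$
in \eqref{3term} produces a defect. Start with three curves that meet pairwise
once, with lengths $a_0,b_0,c_0$, and subdivide the three cones between them
repeatedly. The linear interpolations of $\ell$ decrease to~$\ell$. Adding the
defects, we get by monotone convergence
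\[ 4\,\Theta(t)\;=\;
\frac{\sinh\frac t2(a_0+b_0+c_0)}
{\sinh\frac{ta_0}2\sinh\frac{tb_0}2\sinh\frac{tc_0}2}
+\sum\frac{\sinh\frac t2(a+b-c)}
{\sinh\frac{ta}2\sinh\frac{tb}2\sinh\frac{tc}2}\,. \]
The sum runs over the other triangles of the Farey tessellation, and $c$ belongs
to the vertex farthest from the initial triangle.

Every term is even in~$t$. The numbers $a+b-c$ are exponentially small in~$c$,
\cite{MR}, while the number of triangles grows polynomially. For the modular
torus the coefficients of $t^{-2}$ add up to $R_2\approx0.8918$, and
$2R_2/\pi^2\approx0.1807$ is the constant in Zagier's count of Markoff
triples~\cite{Za}.

\section{Definitions and results}\label{sect-def}

We fix the coordinates on $\cM$ and introduce the class of tame functions. Then
we state two results, Theorems \ref{thm-tame} and~\ref{thm-cone}, and derive
from them the assertions of the introduction. The letter $C$ denotes positive
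constants that may change from line to line.

\subsection{Length functions}\label{sect-length}
The surface $X$ is connected and oriented. A \emph{simple multicurve} is the
isotopy class of a finite union of disjoint simple closed curves, none of them
null-homotopic or peripheral. Parallel components and the empty union are
allowed.

Let $F$ be a positive, locally H\"older continuous function on the unit tangent
bundle of~$X$, invariant under $v\mapsto-v$. From now on $\ell(\alpha)$ is the
sum, over the components of~$\alpha$, of the integral of $F$ along the
corresponding closed geodesic. The hyperbolic length is the case $F=1$. On a
closed surface, the length function of a negatively curved metric has this form,
as does the symmetrized length function of a Hitchin representation;
see~\cite{Sa}.

\subsection{Dehn--Thurston coordinates}\label{sect-DT}
Choose a pants decomposition of $X$, with $h=d/2$ interior curves. A multicurve
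has intersection numbers $\mu_i\geq0$ and twisting numbers $\nu_i$ along these
curves. We put $\mu=0$ for the ends of~$X$. Let $\Lambda\subset\Z^d$ be the
subgroup of finite index in which $\mu_a+\mu_b+\mu_c$ is even for every pair of
pants with boundary $a,b,c$. Let $\cQ$ be the quotient of
$[0,\infty)^h\times\R^h$ in which $\nu_i$ is identified with $-\nu_i$ whenever
$\mu_i=0$. It is a product of $h$ topological planes. Dehn's theorem,
\cite[\S1.2]{PH}, states that the coordinates $(\mu,\nu)$ give a bijection from
$\cM$ to the set of points of $\cQ$ that come from~$\Lambda$.

The hyperplanes $\nu_i=0$ and $\mu_a=\mu_b+\mu_c$ cut $[0,\infty)^h\times\R^h$
into finitely many pointed rational polyhedral cones. Each of these closed cones
maps injectively to~$\cQ$. Let $\Phi$ be the set of images of the cones and of
all their faces, including~$\{0\}$. We view each $\sigma\in\Phi$ as a cone
in~$\R^d$ by choosing a lift. The relative interiors $\sigma^\circ$ form a
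partition of~$\cQ$. We write $\rho\leq\sigma$ if $\rho$ is a face of~$\sigma$.

We shall use the Euler characteristic with compact supports. It is additive on
the finite partitions that occur below, and equals $(-1)^r$ on a non-empty
relatively open convex set of dimension~$r$.

\begin{lemma}\label{lem-euler}
For each $\rho\in\Phi$ we have $\sum_{\sigma\geq\rho}(-1)^{\dim\sigma}=1$.
\end{lemma}
\begin{proof}
Take $x\in\rho^\circ$. Define a neighborhood $U$ of $x$ in $\cQ$ by
$|\mu_i-\mu_i(x)|<\e$ and $|\nu_i-\nu_i(x)|<\e$, with $\nu_i$ replaced by
$|\nu_i|$ if $\mu_i(x)=0$. For small $\e$ it is a product of $h$ open disks, and
it meets $\sigma^\circ$ exactly if $\sigma\geq\rho$. Since $\nu_i$ does not
change sign on~$\sigma$, the set $U\cap\sigma^\circ$ is relatively open and
convex. So the sum is the Euler characteristic of~$U$, which is $(-1)^d=1$.
\end{proof}

\subsection{Tame functions}\label{sect-tame}
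In this subsection $\sigma$ is any pointed rational polyhedral cone in~$\R^d$,
and $\Lambda$ is any subgroup of finite index in~$\Z^d$.

Let $\cA_H$ be the set of hyperplanes $a\cdot x=0$ with $0\neq a\in\Z^d$ and
$\max_i|a_i|\leq H$. A \emph{cell} of $\cA_H$ is an intersection of closed
half-spaces, one for each hyperplane. A function on $\sigma$ is \emph{piecewise
linear of height~$H$} if it is linear on the intersection of $\sigma$ with each
cell. Such functions are continuous and homogeneous, and they form a vector
space that increases with~$H$.

\begin{definition}\label{def-tame}
A function $\ell:\sigma\cap\Lambda\rightarrow\R$ is \emph{tame} if there are
constants $c,C>0$ and $0<\vartheta<1$, and for each $k\geq1$ a piecewise linear
function $\ell_k$ on $\sigma$ of height $Ck$, such that
\begin{equation}\label{tame}
\ell(x)\geq c\,|x|\quad\text{and}\quad
|\ell(x)-\ell_k(x)|\leq C\vartheta^k|x|
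\qquad\text{for all }x\in\sigma\cap\Lambda\,.
\end{equation}
\end{definition}

The restriction of a tame function to a face is tame. The geometric half of the
proof, given in \S\ref{sect-tracks}, is:

\begin{theorem}\label{thm-tame}
The length function of \S\ref{sect-length} is tame on each cone of~$\Phi$.
\end{theorem}

We abbreviate
\[ P(s)\;=\;\prod_{j=1}^d(s-j)\,,\qquad \eta(s)\;=\;1+\max(0,-\re s)\,. \]
For a tame function $\ell$ on $\sigma\neq\{0\}$ and $\re s>d$ we put
\[ Z_\sigma(s)\;=\;\sum_{x\in\sigma^\circ\cap\Lambda}\ell(x)^{-s}\,. \]
The analytic half, given in \S\ref{sect-cones}, is:

\begin{theorem}\label{thm-cone}
Let $\ell$ be tame on $\sigma\neq\{0\}$.
\begin{enumerate}
\item[i)] The function $P(s)Z_\sigma(s)$ extends to an entire function, bounded
by $(2+|s|)^{C\eta(s)}$ for $\re s\leq d+1$.
\item[ii)] For the faces $\rho\neq\{0\}$ of $\sigma$ define the formal Laurent
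series
\[ \hat\Theta_\rho(t)\;=\;\sum_{j\geq-d}t^j\,
\Res_{s=-j}\,\Gamma(s)Z_\rho(s)\,, \]
and put $\hat\Theta_{\{0\}}=1$. Then
\begin{equation}\label{recip}
\hat\Theta_\sigma(-t)\;=\;(-1)^{\dim\sigma}\sum_{\rho\leq\sigma}
\hat\Theta_\rho(t)\,.
\end{equation}
\end{enumerate}
\end{theorem}

\subsection{The zeta function of multicurves}\label{sect-proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By Dehn's theorem $Z$ is the sum of the $Z_\sigma$ over the non-zero cones
of~$\Phi$. So Theorems \ref{thm-tame} and~\ref{thm-cone} give the continuation
and assertion~iii), and show that the poles are simple and lie in
$\{1,\ldots,d\}$.

Put $\hat\Theta=\sum_{\sigma\in\Phi}\hat\Theta_\sigma$. Relation \eqref{recip},
which also holds for $\sigma=\{0\}$, and Lemma~\ref{lem-euler} give
\[ \hat\Theta(-t)\;=\;\sum_{\rho\in\Phi}\hat\Theta_\rho(t)
\sum_{\sigma\geq\rho}(-1)^{\dim\sigma}\;=\;\hat\Theta(t)\,. \]
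Hence $\Gamma(s)Z(s)$ is holomorphic at all odd integers. At the positive ones
this means that $Z$ has no pole. At the negative ones it means that $Z$
vanishes.

Finally, \eqref{tame} with $k=1$ gives $\ell(x)\leq C|x|$. So
$Z(s)\rightarrow\infty$ as $s\downarrow d$.
\end{proof}

\subsection{Smoothed counts}\label{sect-smooth}

\begin{proof}[Proof of Corollary~\ref{cor-smooth}]
The Mellin transform $\tilde\varphi$ is meromorphic and decreases rapidly in
vertical strips. Its poles are simple and lie at the integers $-k\leq0$, with
residues $\varphi^{(k)}(0)/k!$. The empty multicurve contributes $\varphi(0)$.
The others contribute
\[ \frac1{2\pi i}\int_{\re s=d+1}Z(s)\,\tilde\varphi(s)\,L^s\,ds\,. \]
By Theorem~\ref{thm-main} iii) we can move the line of integration to
$\re s=-N-\frac12$. Parts i) and ii) of that theorem give the residues.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-simple}]
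For $d=2$ every non-empty multicurve is a multiple of a single curve. Hence
$\sum_\gamma\ell(\gamma)^{-s}=Z(s)/\zeta(s)$, which gives~i). Under the
hypothesis in~ii), the function $1/\zeta$ has polynomial growth on
$\re s\geq\beta+\e$, by the argument in \cite[\S14.2]{Ti}. We then move the line
of integration to $\re s=\beta+\e$.

On the modular torus, each Markoff triple other than $(1,1,1)$ and $(1,1,2)$
corresponds to six simple closed geodesics, and these two to three each. The
length is given by $2\cosh(\ell/2)=3m$; see, for instance, \cite{Ris}. So
$\ell=2\log3m+O(m^{-2})$. There are $O(\log^2x)$ triples with $m\leq x$.
Therefore $\sum(\log3m)^{-s}-2^sZ(s)/(6\zeta(s))$ is entire.
\end{proof}

\section{Length functions on train tracks}\label{sect-tracks}

Here we prove Theorem~\ref{thm-tame}. It suffices to treat a cone
$\sigma\in\Phi$ of dimension~$d$, which we now fix. We write the length as a sum
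of local contributions in \S\ref{sect-local}, and count how often each
contribution occurs in \S\ref{sect-itin}.

\subsection{Standard train tracks}\label{sect-standard}
We use the following properties of the standard train tracks of Penner and
Harer, \cite[\S\S1.4, 1.5, 2.6]{PH}. The universal cover of $X$ is viewed as a
convex subset of the hyperbolic plane.

\begin{proposition}\label{prop-PH}
There is a train track $\cT$ on $X$, and for each branch $e$ a linear form $w_e$
on $\R^d$ with coefficients in $\frac12\Z$, with the following properties.
\begin{enumerate}
\item[i)] The map $x\mapsto(w_e(x))_e$ is injective. For
$x\in\sigma\cap\Lambda$ the $w_e(x)$ are non-negative integers satisfying the
switch conditions. The multicurve with coordinates $x$ is obtained by replacing
each branch $e$ by $w_e(x)$ parallel strands, and joining the strands at the
switches without crossings.
\item[ii)] There is $\lambda\geq1$ such that the successive switches $v_i$ on a
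lift of any bi-infinite train path satisfy
\begin{equation}\label{qg}
\lambda^{-1}|i-j|-\lambda\;\leq\;\dist(v_i,v_j)\;\leq\;\lambda\,|i-j|\,.
\end{equation}
\end{enumerate}
\end{proposition}

Part~ii) does not depend on the hyperbolic structure. The standard tracks are
transversely recurrent, so $\cT$ has small geodesic curvature for some complete
structure $X_1$ of finite area. This gives \eqref{qg} on~$X_1$. The lower bound
passes to $X$ through a Lipschitz homotopy equivalence $X\rightarrow X_1$, and
the upper bound is trivial.

Since $\sigma$ is the closure of the union of its rational rays, i) implies
\begin{equation}\label{weights}
C^{-1}|x|\;\leq\;\sum_ew_e(x)\;\leq\;C\,|x|\qquad(x\in\sigma)\,.
\end{equation}

\subsection{Local contributions to the length}\label{sect-local}
Let $x\in\sigma\cap\Lambda$. A \emph{passage} of $x$ is one of the strands over
a branch of~$\cT$, together with a direction. There are $2\sum_ew_e(x)$
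passages. Following the multicurve forward and backward from a passage $\pi$
gives a periodic train path $(e_i)_{i\in\Z}$ of directed branches, with $\pi$
lying over~$e_0$. We call $(e_{-k},\ldots,e_k)$ the \emph{$k$-itinerary}
of~$\pi$.

Lift the path, and let the lift of $e_i$ run from $v_i$ to $v_{i+1}$. Let $A(u)$
be the oriented unit speed geodesic with the same end points at infinity. It
covers the closed geodesic of the component containing~$\pi$. Let $A(u_i)$ be
the orthogonal projection of $v_i$ to~$A$. By \eqref{qg} and the stability of
quasi-geodesics there is a constant $D$, depending only on $X$ and~$\cT$, such
that
\begin{equation}\label{morse}
\dist\bigl(v_i,A(u_i)\bigr)\leq D\,,\qquad
u_j-u_i\geq D^{-1}(j-i)-D\quad\text{for }i<j\,.
\end{equation}
Moreover $|u_{i+1}-u_i|\leq\lambda$. Thus all these geodesics project into one
compact subset of~$X$. Over a compact neighborhood of this subset, $F$ is
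uniformly H\"older continuous and lies between two positive constants. We define
the signed integral
\[ f(\pi)\;=\;\int_{u_0}^{u_1}F\bigl(A'(u)\bigr)\,du\,. \]

\begin{lemma}\label{lem-local}
There are $c,C>0$ and $0<\vartheta<1$ with the following properties.
\begin{enumerate}
\item[i)] For $x\in\sigma\cap\Lambda$ we have $\ell(x)=\frac12\sum_\pi f(\pi)$,
summed over the passages of~$x$, and $\ell(x)\geq c\,|x|$.
\item[ii)] If two passages $\pi$ and $\pi'$, possibly of different multicurves,
have the same $k$-itinerary, then $|f(\pi)-f(\pi')|\leq C\vartheta^k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that a component consists of $N$ strands. Then $u_{i+N}-u_i$ is the
hyperbolic length of its geodesic. So the $f(\pi)$ of the $N$ passages in one
direction add up to the integral of $F$ over this geodesic. There are two
directions, which gives the formula in~i). Applying \eqref{morse} to many
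periods shows that the hyperbolic length is at least $N/D$. With \eqref{weights}
we obtain the lower bound.

For ii) we may assume that $k$ is large, since $f$ is bounded. Choose lifts of
the two paths that share $v_{-k},\ldots,v_{k+1}$. By \eqref{morse} the two
geodesics contain oriented segments whose initial points are within $D$ of
$v_{-k}$ and whose end points are within $D$ of $v_{k+1}$. On both segments the
projections of $v_0$ and $v_1$ have distance at least $k/D-C$ from the ends.

In the hyperbolic plane, two segments with corresponding ends at bounded
distance are $O(e^{-R})$-close, together with their tangent vectors, at distance
$R$ from the ends. So the two geodesics are $O(e^{-k/D})$-close near $v_0$
and~$v_1$, and so are the projections of these points. The H\"older continuity
of $F$ gives~ii).
\end{proof}

\subsection{Counting itineraries}\label{sect-itin}
For a train path $p=(e_{-k},\ldots,e_k)$ of directed branches, let $N_p(x)$ be
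the number of passages of $x$ with $k$-itinerary~$p$.

\begin{lemma}\label{lem-itin}
There is a constant $C$, independent of $k\geq1$ and~$p$, such that $N_p$ is the
restriction to $\sigma\cap\Lambda$ of a piecewise linear function of
height~$Ck$.
\end{lemma}
\begin{proof}
Label the strands over a directed branch $e$ from left to right by
$\frac12,\frac32,\ldots,w_e-\frac12$. Suppose that $e$ is followed by $e'$ at a
switch. Let $S$ be the total weight of the branch ends that enter the switch to
the left of~$e$, and $S'$ the total weight of those that leave it to the left
of~$e'$. The strands are joined in their left to right order. So the strand with
label $y$ over $e$ continues over $e'$ exactly if $0<y+S-S'<w_{e'}$, and its new
label is $y+S-S'$.

We iterate this in both directions. A number $y\in\Z+\frac12$ is the label of a
passage over $e_0$ with $k$-itinerary $p$ exactly if
\[ 0\;<\;y+b_i(x)\;<\;w_{e_i}(x)\qquad(-k\leq i\leq k)\,. \]
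Here $b_0=0$, and $\pm b_i$ is a sum of $|i|$ expressions $S-S'$. The linear
forms $b_i$ depend only on~$p$ and are integral on $\sigma\cap\Lambda$. Their
coefficients are in $\frac12\Z$ and of size $O(k)$. Hence
\begin{equation}\label{Np}
N_p\;=\;\max\Bigl(0,\;\min_i\,(w_{e_i}-b_i)-\max_i\,(-b_i)\Bigr)\,.
\end{equation}
Twice the difference of any two of the forms $w_{e_i}-b_i$ and $-b_j$ has
integral coefficients of size at most $Ck$. So on a cell of $\cA_{Ck}$ these
forms have a fixed order, and the right hand side of \eqref{Np} is linear there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-tame}]
For each path $p$ with $2k+1$ branches that is the $k$-itinerary of a passage of
some $x\in\sigma\cap\Lambda$, choose one such passage $\pi_p$. With $N_p$ as in
\eqref{Np}, put
\[ \ell_k\;=\;\frac12\sum_pf(\pi_p)\,N_p\,. \]
This finite sum is piecewise linear of height $Ck$ by Lemma~\ref{lem-itin}. For
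$x\in\sigma\cap\Lambda$ it arises from the formula in Lemma~\ref{lem-local} i)
by replacing each $f(\pi)$ by $f(\pi_p)$, where $p$ is the $k$-itinerary
of~$\pi$. Part~ii) of that lemma and \eqref{weights} give
$|\ell(x)-\ell_k(x)|\leq C\vartheta^k|x|$.
\end{proof}

\section{Zeta functions of cones}\label{sect-cones}

This section contains the proof of Theorem~\ref{thm-cone}. The point is that all
estimates are polynomial in the height.

\subsection{Barnes zeta functions}\label{sect-barnes}
For positive $b$ and $a=(a_1,\ldots,a_r)$, and for $\re s>r$, put
\[ \zeta(s;b\,|\,a)\;=\;\sum_{n\in\Z_{\geq0}^r}(b+n\cdot a)^{-s}\,,\qquad
\theta(t;b\,|\,a)\;=\;\frac{e^{-bt}}{\prod_i(1-e^{-a_it})}\,. \]
The continuation of this zeta function is due to Barnes \cite{Ba}. We need a
bound that is uniform in the parameters.

\begin{lemma}\label{lem-barnes}
Let $1\leq r\leq M$ and $H\geq2$, and let $b$ and the $a_i$ lie in $[H^{-1},H]$.
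The function $\zeta(s;b\,|\,a)\prod_{j=1}^M(s-j)$ is entire. For
$\re s\leq M+2$ it is bounded by
\[ \bigl(H\,(2+|s|)\bigr)^{C\eta(s)}\,, \]
where $C$ depends only on~$M$. The residue of $\Gamma(s)\,\zeta(s;b\,|\,a)$ at
$s=-j$ is the coefficient of $t^j$ in the Laurent expansion of
$\theta(t;b\,|\,a)$ at~$0$.
\end{lemma}
\begin{proof}
The function $\theta$ is holomorphic for $\re t>0$ and for $0<|t|<2\pi/H$. On
the circle $|t|=2/H$ we have $|bt|\leq2$ and $2H^{-2}\leq|a_it|\leq2$, so
$\theta=O(H^{2r})$ there. Hence $\theta(t)=\sum_{j\geq-r}\theta_jt^j$ with
$\theta_j=O\bigl(H^{2r}(H/2)^j\bigr)$.

For $\re s>r$ we have
$\Gamma(s)\,\zeta(s;b\,|\,a)=\int_0^\infty\theta(t)\,t^{s-1}\,dt$. We turn the
path to the ray $\arg t=\psi$, with $|\psi|<\frac\pi2$, and split it at
$|t|=1/H$:
\begin{equation}\label{ray}
e^{-i\psi s}\,\Gamma(s)\,\zeta(s;b\,|\,a)\;=\;
\sum_{j\geq-r}\frac{\theta_j\,e^{i\psi j}H^{-s-j}}{s+j}
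+\int_{1/H}^\infty\theta(ue^{i\psi})\,u^{s-1}\,du\,.
\end{equation}
The right hand side is meromorphic on~$\C$. This gives the continuation, the
position of the poles and the residues. The identity holds for all $s$
and~$\psi$.

Now let $\re s\leq M+3$, and let $s$ have distance at least $\frac14$ from~$\Z$.
Put $\e=(2+|s|)^{-1}$. Take $\psi=\pm(\frac\pi2-\e)$, with the sign of $\im s$.
Then $|e^{i\psi s}|\leq e^{1-\pi|\im s|/2}$. The series in \eqref{ray} is
$O(H^{2r+\eta(s)})$. On the path of integration $\re t\geq u\e/2$ and
$u\geq1/H$, so
\[ |1-e^{-a_it}|\geq\frac\e{4H^2}\,,\qquad |e^{-bt}|\leq e^{-u\e/(2H)}\,,
\qquad |u^{s-1}|\leq H^{\eta(s)}+u^{M+2}\,. \]
Hence the integral is at most $(H/\e)^{C\eta(s)}$. Stirling's formula and the
reflection formula give, uniformly for $\re s\leq M+3$,
\[ 1/\Gamma(s)\;=\;O\bigl((2+|s|)^{\eta(s)}\,e^{\pi|\im s|/2}\bigr)\,. \]
The exponential factors cancel, and the bound follows for these~$s$. The maximum
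principle extends it to the disks of radius $\frac14$ around the integers.
\end{proof}

\subsection{Subdivisions}\label{sect-subdiv}
Let $\tau$ be a simplicial cone with linearly independent generators
$v_1,\ldots,v_r\in\Lambda$, where $r\geq1$. Put
\[ \Pi_\tau\;=\;\Lambda\cap\Bigl\{\sum_iy_iv_i\;:\;0<y_i\leq1\Bigr\}\,. \]
Each point of $\tau^\circ\cap\Lambda$ is uniquely of the form $u+\sum_in_iv_i$
with $u\in\Pi_\tau$ and $n\in\Z^r_{\geq0}$. If $f$ is linear on $\tau$ and
positive away from~$0$, and $f(v)$ denotes $(f(v_1),\ldots,f(v_r))$, then
\begin{align}
\label{cone-zeta}
\sum_{x\in\tau^\circ\cap\Lambda}f(x)^{-s}
&\;=\;\sum_{u\in\Pi_\tau}\zeta\bigl(s;f(u)\,|\,f(v)\bigr)\,,\\
\label{cone-theta}
\sum_{x\in\tau^\circ\cap\Lambda}e^{-tf(x)}
&\;=\;\sum_{u\in\Pi_\tau}\theta\bigl(t;f(u)\,|\,f(v)\bigr)\,.
\end{align}

\begin{lemma}\label{lem-subdiv}
There is a constant $A$, depending only on $\sigma$ and~$\Lambda$, such that for
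each $H\geq2$ the cone $\sigma$ has a subdivision into a simplicial fan
$\Delta_H$ with the following properties. Each cone lies in a cell of~$\cA_H$.
There are at most $H^A$ cones. The generators can be chosen such that
$\#\Pi_\tau\leq H^A$, and such that all generators and all points of $\Pi_\tau$
have norm at most~$H^A$.
\end{lemma}
\begin{proof}
The hyperplanes of $\cA_H$ cut $\sigma$ into a fan of pointed cones. Each ray of
this fan lies in $d-1$ independent hyperplanes, taken from $\cA_H$ and from a
fixed finite set of rational hyperplanes defining~$\sigma$. By Cramer's rule the
ray is generated by a vector in $\Lambda$ of norm $O(H^{d-1})$. So there are
$O(H^{d(d-1)})$ rays.

The fan has a simplicial subdivision without new rays, obtained by pulling the
rays in a fixed order. A simplicial cone is determined by at most $d$ rays. The
points of $\Pi_\tau$ are integral vectors of norm $O(H^{d-1})$. All assertions
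follow.
\end{proof}

The interior $\sigma^\circ$ is the disjoint union of those $\tau^\circ$, with
$\tau\in\Delta_H$, that it contains. The same holds for each face of~$\sigma$.

\subsection{Meromorphic continuation}\label{sect-cont}

\begin{proof}[Proof of Theorem~\ref{thm-cone} i)]
The rays through points of $\Lambda$ are dense in~$\sigma$, and the $\ell_k$ are
continuous and homogeneous. So \eqref{tame} provides $k_0\geq1$ such that for
all $k\geq k_0$ and all $x\in\sigma$
\begin{equation}\label{lk}
\tfrac c2\,|x|\leq\ell_k(x)\leq C|x|\,,\qquad
|\ell_{k+1}(x)-\ell_k(x)|\leq C\vartheta^k|x|\,.
\end{equation}
Put $Z_{\sigma,k}(s)=\sum_{x\in\sigma^\circ\cap\Lambda}\ell_k(x)^{-s}$. By
\eqref{cone-zeta} this is a finite sum of Barnes zeta functions, so
$PZ_{\sigma,k}$ is entire. For $\re s>d$ dominated convergence gives
\begin{equation}\label{tele}
PZ_\sigma\;=\;PZ_{\sigma,k_0}
+\sum_{k\geq k_0}P\,(Z_{\sigma,k+1}-Z_{\sigma,k})\,.
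\end{equation}

We estimate the term with index~$k$. Let $H=C(k+1)\geq2$ be a common height of
$\ell_k$ and $\ell_{k+1}$. Put $\delta=\ell_{k+1}-\ell_k$, and
$f_z=\ell_k+z\delta$ for $0\leq z\leq1$. All $f_z$ are linear on the cones of the
\emph{same} fan $\Delta_H$. For $\tau\in\Delta_H$ and $u\in\Pi_\tau$ write
$b=f_z(u)$ and $a_i=f_z(v_i)$. Let $a^{(i)}=(a_1,\ldots,a_r,a_i)$. Since $n_i$
is the number of ways to write $n_i-1$ as an ordered sum of two non-negative
integers,
\[ \sum_nn_i\,(b+n\cdot a)^{-s-1}\;=\;
\zeta\bigl(s+1;b+a_i\,|\,a^{(i)}\bigr)\,. \]
Termwise differentiation for $\re s>d$ therefore gives
\begin{equation}\label{deriv}
\begin{aligned}
\frac\partial{\partial z}\,\zeta(s;b\,|\,a)\;=\;
&-s\,\delta(u)\,\zeta(s+1;b\,|\,a)\\
&-s\sum_{i=1}^r\delta(v_i)\,\zeta\bigl(s+1;b+a_i\,|\,a^{(i)}\bigr)\,.
\end{aligned}
\end{equation}
We multiply by $P(s)$, integrate over $z\in[0,1]$, and sum over $u$ and over the
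$\tau$ with $\tau^\circ\subset\sigma^\circ$. By \eqref{cone-zeta} the left hand
side becomes $P\,(Z_{\sigma,k+1}-Z_{\sigma,k})$.

On the right we have $s\,P(s)=\prod_{j=1}^{d+1}\bigl((s+1)-j\bigr)$. So
Lemma~\ref{lem-barnes}, with $M=d+1$ and the argument $s+1$, shows that each
term is entire, and the resulting identity holds on~$\C$. By
Lemma~\ref{lem-subdiv} and \eqref{lk} there is a constant $A'$, independent
of~$k$ and~$z$, such that:
\begin{itemize}
\item the number of terms is at most $(k+1)^{A'}$;
\item all parameters of the Barnes functions lie between $(k+1)^{-A'}$ and
$(k+1)^{A'}$;
\item $|\delta(u)|$ and $|\delta(v_i)|$ are at most $\vartheta^k(k+1)^{A'}$.
\end{itemize}
Since $\eta(s+1)\leq\eta(s)$, we obtain for $\re s\leq d+2$
\begin{equation}\label{step}
\bigl|P(s)\bigl(Z_{\sigma,k+1}(s)-Z_{\sigma,k}(s)\bigr)\bigr|\;\leq\;
\vartheta^k\,\bigl((k+1)(2+|s|)\bigr)^{C\eta(s)}\,.
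\end{equation}

Thus the series in \eqref{tele} converges locally uniformly on $\re s<d+2$, and
it continues $PZ_\sigma$ to an entire function. For $y\geq1$ we have
$\sum_k\vartheta^k(k+1)^y\leq(Cy)^y$. We apply this with $y=C\eta(s)$, and note
that $\eta(s)\leq2+|s|$. Together with Lemma~\ref{lem-barnes} for the term
$PZ_{\sigma,k_0}$, this gives the bound in the theorem.
\end{proof}

\subsection{Reciprocity}\label{sect-recip}

\begin{proof}[Proof of Theorem~\ref{thm-cone} ii)]
We first prove the relation for $f=\ell_k$ with $k\geq k_0$. Let $\Delta$ be a
fan as in Lemma~\ref{lem-subdiv} on whose cones $f$ is linear. For
$\tau\in\Delta$ let $\theta_\tau(t)$ be the meromorphic function
\eqref{cone-theta}, and put $\theta_{\{0\}}=1$. We have
\[ \theta\bigl(-t;f(u)\,|\,f(v)\bigr)\;=\;(-1)^r\,
\frac{e^{-tf(v_1+\cdots+v_r-u)}}{\prod_i(1-e^{-tf(v_i)})}\,. \]
As $u$ runs over $\Pi_\tau$, the point $v_1+\cdots+v_r-u$ runs over the points
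$\sum_iy_iv_i\in\Lambda$ with $0\leq y_i<1$. Their translates by the
$\sum_in_iv_i$ fill the closed cone $\tau\cap\Lambda$. Hence
\[ \theta_\tau(-t)\;=\;(-1)^{\dim\tau}\sum_{\tau'\leq\tau}\theta_{\tau'}(t)\,.
\]

We sum this over the $\tau$ with $\tau^\circ\subset\sigma^\circ$. The
coefficient of $\theta_{\tau'}(t)$ is the sum of $(-1)^{\dim\tau}$ over those of
these $\tau$ that contain~$\tau'$. Let $U$ be a small open ball around a point
of $(\tau')^\circ$. The sets $U\cap\tau^\circ$, for the $\tau$ just mentioned,
are non-empty, relatively open and convex, and they partition
$U\cap\sigma^\circ$. Taking Euler characteristics shows that the coefficient is
$(-1)^{\dim\sigma}$.

For a face $\rho$ of $\sigma$, let $\Theta_{\rho,k}$ be the sum of the
$\theta_\tau$ with $\tau^\circ\subset\rho^\circ$. We have proved that
\begin{equation}\label{recip-k}
\Theta_{\sigma,k}(-t)\;=\;(-1)^{\dim\sigma}\sum_{\rho\leq\sigma}
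\Theta_{\rho,k}(t)\,.
\end{equation}
For $\rho\neq\{0\}$ the coefficient of $t^j$ in $\Theta_{\rho,k}$ is the residue
of $\Gamma(s)Z_{\rho,k}(s)$ at $s=-j$, by Lemma~\ref{lem-barnes}. In
\S\ref{sect-cont} we saw that $PZ_{\rho,k}$ tends to $PZ_\rho$ locally uniformly
on $\re s<d+2$. So each coefficient of $\Theta_{\rho,k}$ tends to the
corresponding coefficient of $\hat\Theta_\rho$ as $k\rightarrow\infty$, and
\eqref{recip-k} gives \eqref{recip}.
\end{proof}

\begin{thebibliography}{EMM}

\bibitem[ABC]{ABC} J.E.~Andersen, G.~Borot, S.~Charbonnier, V.~Delecroix,
A.~Giacchetto, D.~Lewa\'nski, C.~Wheeler, \emph{Topological recursion for
Masur--Veech volumes}, arXiv:1905.10352.

\bibitem[Ba]{Ba} E.W.~Barnes, \emph{On the theory of the multiple gamma
function}, Trans. Cambridge Philos. Soc. \textbf{19} (1904), 374--425.

\bibitem[BS]{BS} J.~Birman, C.~Series, \emph{Geodesics with bounded intersection
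number on surfaces are sparsely distributed}, Topology \textbf{24} (1985),
217--225.

\bibitem[Bo]{Bo} F.~Bonahon, \emph{Geodesic laminations with transverse H\"older
distributions}, Ann. Sci. \'Ecole Norm. Sup. \textbf{30} (1997), 205--240.

\bibitem[EMM]{EMM} A.~Eskin, M.~Mirzakhani, A.~Mohammadi, \emph{Effective
counting of simple closed geodesics on hyperbolic surfaces}, J. Eur. Math. Soc.
\textbf{24} (2022), 3059--3108.

\bibitem[Ki]{Ki} J.~Kim, \emph{A reciprocity formula on multicurves},
arXiv:2211.16279.

\bibitem[LZ]{LZ} J.~Lewis, D.~Zagier, \emph{Period functions for Maass wave
forms.~I}, Ann. of Math. \textbf{153} (2001), 191--258.

\bibitem[MR]{MR} G.~McShane, I.~Rivin, \emph{Simple curves on hyperbolic tori},
C.~R. Acad. Sci. Paris S\'er.~I \textbf{320} (1995), 1523--1528.

\bibitem[Mi]{Mi} M.~Mirzakhani, \emph{Growth of the number of simple closed
geodesics on hyperbolic surfaces}, Ann. of Math. \textbf{168} (2008), 97--125.

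\bibitem[PH]{PH} R.C.~Penner with J.L.~Harer, \emph{Combinatorics of train
tracks}, Ann. of Math. Studies \textbf{125}, Princeton University Press, 1992.

\bibitem[Ris]{Ris} M.S.~Risager, \emph{Counting Markov triples and simple
geodesics}, arXiv:2610.36069.

\bibitem[Riv]{Riv} I.~Rivin, \emph{A simpler proof of Mirzakhani's simple curve
asymptotics}, Geom. Dedicata \textbf{114} (2005), 229--235.

\bibitem[Sa]{Sa} A.~Sambarino, \emph{Quantitative properties of convex
representations}, Comment. Math. Helv. \textbf{89} (2014), 443--488.

\bibitem[Sh]{Sh} T.~Shintani, \emph{On evaluation of zeta functions of totally
real algebraic number fields at non-positive integers}, J. Fac. Sci. Univ. Tokyo
Sect. IA Math. \textbf{23} (1976), 393--417.

\bibitem[St]{St} R.P.~Stanley, \emph{Combinatorial reciprocity theorems}, Adv.
Math. \textbf{14} (1974), 194--253.

\bibitem[Ti]{Ti} E.C.~Titchmarsh, \emph{The theory of the Riemann
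zeta-function}, second edition, Oxford University Press, 1986.

\bibitem[Wh]{Wh} J.P.~Whang, \emph{Global geometry on moduli of local systems
for surfaces with boundary}, Compos. Math. \textbf{156} (2020), 1517--1559.

\bibitem[Za]{Za} D.~Zagier, \emph{On the number of Markoff numbers below a given
bound}, Math. Comp. \textbf{39} (1982), 709--723.

\end{thebibliography}

\end{document}
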